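# Automorphisms and commensurability of spherical Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an Artin group of type $D_n$, $E_6$, $E_7$, $E_8$, $F_4$, $H_3$ or $H_4$. We prove that every embedding of a finite-index subgroup of $A/Z(A)$ into the central quotient of an irreducible spherical Artin group of the same rank is standard. This completes the classification of spherical Artin groups up to commensurability. It also completes the determination of the automorphism groups of the irreducible ones.

## 1. Introduction

Let $A$ be an irreducible Artin group of spherical type, with standard generating set $S$ and rank $n=|S|$. Put $\bar A=A/Z(A)$.

### Previous results

The group $\operatorname{Aut}(A)$ is known in types $A_n$ (Dyer–Grossman [DG]), $B_n$ (Charney–Crisp [CC]), $I_2(m)$ [GHMR], $D_4$ (Soroko [So]), $D_n$ for $n\ge6$ (Castel–Paris [CaP]) and $D_5$ (Paris–Soroko [PS2], 2026). The abstract commensurator of $\bar A$ is known in types $A_n$ and $B_n$ for $n\ge3$ [CC], and in type $D_4$ [So]. Most of these proofs use mapping class groups, and those methods are unavailable in the exceptional types. Finding the remaining automorphism groups is the spherical part of [PS1, Problem 7.2].

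Cumplido and Paris [CuP] proved the following about commensurability.

- Commensurable spherical Artin groups have the same rank.
- Two such groups are commensurable if and only if their irreducible components can be matched in commensurable pairs.
- Two irreducible ones are commensurable if and only if their central quotients are.
- The types commensurable with $A_n$ are $A_n$, $B_n$ and, for $n=2$, all $I_2(m)$.

Soroko [So] separated $D_4$ from $F_4$ and $H_4$. The pairs $(F_4,H_4)$, $(D_6,E_6)$, $(D_7,E_7)$ and $(D_8,E_8)$ remained open.

### New results

Call an isomorphism of Artin groups *standard* if it is a composite of isomorphisms of Coxeter graphs, inner automorphisms, and the inversion $\iota:s\mapsto s^{-1}$ ($s\in S$).

**Theorem A.** *Let $A$ have type $D_n$ $(n\ge4)$, $E_6$, $E_7$, $E_8$, $F_4$, $H_3$ or $H_4$. Let $A'$ be any irreducible spherical Artin group of the same rank. Every injective homomorphism from a finite-index subgroup of $\bar A$ to $\bar A'$ is induced by a standard isomorphism $A\to A'$.*

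The image is not assumed to have finite index.

**Corollary B.** *Two irreducible spherical Artin groups of different types are commensurable if and only if both have rank $2$, or their types are $A_n$ and $B_n$.*

With the componentwise reduction of [CuP], this classifies all spherical Artin groups up to commensurability.

**Corollary C.** *For $A$ as in Theorem A, we have $\operatorname{Comm}(\bar A)=\operatorname{Aut}(\bar A)$, and every finite-index subgroup of $\bar A$ is co-Hopfian. The outer automorphism groups are as follows.*

| Type | $\operatorname{Out}(\bar A)$ | $\operatorname{Out}(A)$ |
|---|---|---|
| $E_6,E_7,E_8,H_3,H_4$ | $\mathbb Z/2$ | $\mathbb Z/2$ |
| $F_4$ | $(\mathbb Z/2)^2$ | $D_\infty\times\mathbb Z/2$ |
| $D_n$, $n$ odd | $\mathbb Z/2$ | $\mathbb Z/2$ |
| $D_n$, $n\ge6$ even | $(\mathbb Z/2)^2$ | $(\mathbb Z/2)^2$ |
| $D_4$ | $\mathfrak S_3\times\mathbb Z/2$ | $\mathfrak S_3\times\mathbb Z/2$ |

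To my knowledge, the first two rows are new, as are the commensurators in all these types except $D_4$. The last three rows recover known results.

### Method

Digne, Marin and Michel [DMM] control finite-index subgroups through the powers of atoms that they contain. They show that Garside theory recovers an atom from any of its powers, and they test finite-index subgroups in a linear representation. Their Corollary 2.5 gives the following statement (see also [Pa]).

> **(DMM)** An element of $A$ that commutes with a nontrivial power of every $s\in S$ is central.

We extend this recovery of atoms from conjugations to arbitrary embeddings $\phi$. Garside theory shows that the Burau matrix of $\phi(s^N)$ is a pseudo-reflection up to a scalar (§§3–4). We extract compatible $N$-th roots of these matrices (§5) and identify the resulting representation (§6). We then lift the conclusion to the group (§7). The Burau representation need not be faithful, but we prove that it is faithful on the centralizers we use.

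The use of abelian subgroups of maximal rank follows Ivanov's strategy for mapping class groups [Iv]. The invariant Hermitian form is due to Squier [Sq]. For braid groups, Burau matrices and dual normal forms were compared by Calvez and Ito [CI].

## 2. The dual monoid and the Burau representation

In §§2–3, $A$ is any irreducible spherical Artin group of rank $n$. Its Coxeter group $W$ acts on a Euclidean space $V$. All roots are normalized by $(\alpha,\alpha)=2$, and $\alpha_s$ is the simple root of $s\in S$. We write ${}^gx=gxg^{-1}$. The *length* is the homomorphism $A\to\mathbb Z$ sending $S$ to $1$.

### The dual monoid

Let $S=S_+\sqcup S_-$ be the bipartition of the Coxeter graph. Let $\delta_\pm$ be the product of the elements of $S_\pm$, and put $\delta=\delta_+\delta_-$. Its image $c\in W$ has order $h$, and $\delta^h$ is central.

We use the dual Garside structure, whose Garside element is $\delta$. The following facts are in [Be, BW].

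- There is one atom $r_\alpha=r_{-\alpha}$ over each reflection of $W$. Atoms have length $1$ and include $S$.
- The simple elements (divisors of $\delta$) correspond bijectively to the elements below $c$ in the absolute order of $W$.
- A simple element $w$ is determined by its moved space $\operatorname{im}(w-1)$. This space has dimension the length of $w$ and is spanned by roots. An atom $r_\alpha$ divides $w$, on either side, exactly when $\alpha$ lies in it.
- If a product of atoms $r_1\cdots r_k$ is simple, then $r_ir_j$ is simple for $i<j$.
- The defining relations are $r_\alpha r_\beta=r_\gamma r_\alpha$, where $r_\alpha r_\beta$ is simple and $\gamma=\beta-(\beta,\alpha)\alpha$.

The group $A$ is torsion-free and is a lattice for the prefix order $\preccurlyeq$. This order is preserved by left multiplication, and by right multiplication by $\delta$. Put $\inf g=\max\{k:\delta^k\preccurlyeq g\}$ and $\sup g=-\inf g^{-1}$.

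Lee and Lee proved that every abelian subgroup has a conjugate in which each element maximizes $\inf$ in its conjugacy class [LL1, Theorem A]. They also proved that this maximum is the integer part of $\lim_k\inf(g^k)/k$, a rational number with denominator at most $n$ [LL2]. Hence:

> **(LL)** After conjugating an abelian subgroup $T$, we have $\inf(t^k)=k\inf t$ for all $k\ge0$ and all $n!$-th powers $t$ of elements of $T$.

### The Hermitian form

Put $\Lambda=\mathbb R[q^{\pm1}]$, $K=\mathbb R(q)$, $\mathcal O=\mathbb R[[q]]$ and $\hat K=\mathbb R((q))$. Subscripts denote extension of scalars. Write $q=p^2$, and let a bar denote the involution $p\mapsto p^{-1}$.

Set $B=(1-c)^{-1}$ and $\chi(x,y)=(Bx,y)$. Then $\chi(x,y)+\chi(y,x)=(x,y)$, so $\chi(\alpha,\alpha)=1$ for every root. The fixed line of the image of $r_\alpha^{-1}\delta$ in $W$ is $\mathbb RB\alpha$. Therefore
$$r_\alpha r_\beta\text{ is simple}\iff\chi(\alpha,\beta)=0.\tag{1}$$

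Define a Hermitian form by
$$\langle x,y\rangle=p^{-1}\chi(x,\bar y)+p\,\chi(\bar y,x)=p^{-1}\big((1-qc)Bx,\bar y\big).$$
The eigenvalues of $c$ are $e^{-i\beta_j}$, where $\beta_j=2\pi m_j/h$ and the $m_j$ are the exponents. At $p=e^{i\vartheta/2}$, in an orthonormal eigenbasis of $c$,
$$\langle x,x\rangle=\sum_j|x_j|^2\,\frac{\sin((\beta_j-\vartheta)/2)}{\sin(\beta_j/2)}.\tag{2}$$
The $\beta_j$ are symmetric about $\pi$. The smallest is $2\pi/h$, and it occurs once.

### The representation

A *unitary pseudo-reflection* multiplies a non-isotropic line by a scalar $\theta$ with $\theta\bar\theta=1$, and fixes the orthogonal complement pointwise. The formula
$$\rho(r_\alpha)x=x-p\langle x,\alpha\rangle\alpha=x-\big(\chi(x,\alpha)+q\chi(\alpha,x)\big)\alpha$$
defines one, with eigenvalue $-q$.

If $r_\alpha r_\beta$ is simple, then (1) gives $\rho(r_\alpha)\beta=\beta-(\beta,\alpha)\alpha$. So $\rho$ respects the defining relations. It is the Burau representation, and at $q=1$ it is the reflection representation of $W$.

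For connected $I\subset S$, let $A_I=\langle I\rangle$, and let $V_I$ be the span of the corresponding simple roots. Let $\delta_I$ be the subproduct of $\delta$ over $I$, with image $c_I$ of order $h_I$. Then
$$\rho(\delta_I)=q\,c_I\text{ on }V_I,\qquad\rho(\delta_I)=1\text{ on }V_I^\perp.\tag{3}$$
Indeed, for a root $\alpha\in V_I$, factor $\delta_I$ into atoms with $r_\alpha$ last. This last atom multiplies $\alpha$ by $-q$, and each earlier atom acts as its reflection on the span of the later roots.

For $x\in A$ put $L(x)=\rho(x)V_{\mathcal O}$. If $x\preccurlyeq y$, then $L(y)\subset L(x)$, with colength equal to the length of $x^{-1}y$.

For simple $w$ we have $L(w)\supset L(\delta)=qL(1)$. The quotient $L(w)/qL(1)\subset V$ is annihilated by $\chi(\cdot,\alpha)$ whenever $r_\alpha\preccurlyeq w$. By dimension, it is the annihilator of the moved space of $w$. Thus
$$\text{a simple element }w\text{ is determined by }L(w).\tag{4}$$

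## 3. Abelian subgroups of maximal rank

Give $\mathbb Z^n$ the product order. Let $e_i$ be its standard basis and $\mathbf 1=\sum e_i$.

**Proposition 1.** *Let $T\cong\mathbb Z^n$ be a subgroup of $A$ containing a nontrivial power of $\delta^h$. There are a finite-index subgroup $T^\circ$, an injective homomorphism $\tau:T^\circ\to\mathbb Z^n$, an order embedding $f:\mathbb Z^n\to A$, and a basis $u_1,\dots,u_n$ of $V_{\hat K}$ with the following properties.*

1. *$f(v+\mathbf 1)=f(v)\delta$, and $tf(v)=f(v+\tau(t))$ for $t\in T^\circ$.*
2. *Each $u_i$ is an eigenvector of $\rho(T)$. The eigenvalue of $t\in T^\circ$ on it has $q$-adic valuation $\tau_i(t)$.*
3. *$L(f(v))=\bigoplus_iq^{v_i}\mathcal Ou_i$.*
4. *Modulo $q$, each $\rho(f(v))^{-1}q^{v_i}u_i$ is a nonzero multiple of a root.*

*Proof.* The statement is invariant under conjugation. So we may take $T^\circ$ to be the subgroup of $n!$-th powers and assume (LL).

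*Linear forms.* The function $\inf:T^\circ\to\mathbb Z$ is superadditive and positively homogeneous. As for the Thurston norm, it is therefore a minimum of finitely many integral linear forms. Here is the argument, in additive notation.

Given such a function $\sigma$ and an element $u$, put $\sigma_u(t)=\lim_k(\sigma(t+ku)-k\sigma(u))$. The sequence is nondecreasing and bounded by $-\sigma(-t)$. The function $\sigma_u$ is of the same kind as $\sigma$, with $\sigma_u\ge\sigma$ and $\sigma_u(\pm u)=\pm\sigma(u)$. Repeating the operation along a basis yields an integral linear form that dominates $\sigma$ and agrees with it at $u$. Only finitely many integral forms dominate $\sigma$.

Write $\inf=\min(\tau_1,\dots,\tau_m)$ with $m$ minimal. Then $\sup=\max_j\tau_j$. Hence $\tau=(\tau_j)$ is injective, and $m\ge n$. If $\delta^a\in T^\circ$, then $\tau(\delta^a)=a\mathbf 1$.

*The map $f$.* For $v\in\mathbb Z^m$ define
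$$f(v)=\bigvee\{t\delta^k:t\in T^\circ,\ k\in\mathbb Z,\ \tau(t)+k\mathbf 1\le v\}.$$
The set is nonempty and bounded above by $\delta^{\max v}$, so the join exists. The map $f$ is monotone, satisfies statement 1, and has $f(0)=1$.

Fix $j$. By minimality of $m$, some $u\in T^\circ$ has $\tau_j(u)<\tau_i(u)$ for all $i\ne j$. After taking a power and multiplying by a power of $\delta$, we may assume $\tau_j(u)=0$. For large $k$,
$$v_j\mathbf 1\le v+k\tau(u)\le v_j\mathbf 1+2k\tau(u).$$
Thus $\delta^{v_j}\preccurlyeq u^kf(v)\preccurlyeq u^{2k}\delta^{v_j}$, and so $\inf(u^kf(v))=v_j$. It follows that $f(v)\preccurlyeq f(v')$ implies $v\le v'$.

There is now a strict chain of length $m$ from $f(v)$ to $f(v)\delta$. Since $\delta$ has length $n$, we get $m=n$, and every $f(v)^{-1}f(v+e_i)$ is an atom.

*Eigenvectors.* Choose a positive multiple $a$ of $h$ and elements $g_i\in T^\circ$ with $\tau(g_i)=ae_i$. Following $f$ in direction $e_i$ writes
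$$f(v)^{-1}g_i^kf(v)=r_1\cdots r_{ka}.$$
No product $r_jr_{j+1}$ is simple, because $2e_i\not\le\mathbf 1$.

Modulo $q$, the map $\rho(r_\alpha)$ is the projection with kernel $\mathbb R\alpha$ and image $\{\chi(\cdot,\alpha)=0\}$. By (1), the reduction of $\rho(r_1\cdots r_{ka})$ has rank $n-1$ for every $k\ge1$. Its kernel is spanned by a root.

So $0$ is a simple root of the reduced characteristic polynomial of $\rho(g_i)$. By Hensel's lemma, $L(f(v))$ is the direct sum of two invariant submodules. One has rank one, with eigenvalue of valuation $a$. On the other, $\rho(g_i)$ is invertible. The first spans a line $\hat Ku_i$ that is independent of $v$ and is $T$-invariant.

The element $g_1\cdots g_n=\delta^a$ acts by $q^a$. Hence, for $j\ne i$, the eigenvalue of $g_j$ on $u_i$ is a unit. So the $u_i$ form a basis, statement 2 holds, and each $L(f(v))$ splits along this basis. Scale the $u_i$ to be a basis of $L(f(0))$. In the chain
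$$\rho(g_i)L(f(v))\subset L(f(v+e_i))\subset L(f(v)),$$
the second inclusion has colength one. This gives statement 3. The description of the kernel gives statement 4. ∎

**Corollary 2.** *Let $T_0\le T$ have rank $n-1$ and contain a nontrivial power of $\delta^h$. Then $\rho$ is injective on the centralizer of $T_0$.*

*Proof.* Let $y\in\ker\rho$ centralize $T_0$. Either $\langle T_0,y\rangle\cong\mathbb Z^n$, or a positive power of $y$ lies in $T$. In both cases, statement 2 and the injectivity of $\tau$ show that $y$ has finite order. So $y=1$. ∎

## 4. The line attached to a generator

From now on $A$ and $A'$ are as in Theorem A, and $\bar\phi:\bar U\to\bar A'$ is an embedding of a finite-index subgroup of $\bar A$. Primes refer to $A'$.

The elements of $\ker(A\to W)$ of length zero form a group that embeds in $\bar A$ with finite index. The same holds for $A'$. So $\bar\phi$ restricts to an embedding of a finite-index subgroup $U_0$ of the first group into the second. Extend this to an embedding
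$$\phi:U=U_0\times\langle\delta^h\rangle\longrightarrow A',\qquad\delta^h\mapsto\delta'^{h'}.$$
Put $\psi=\rho'\phi$. Fix $N\ge1$ such that $g^N\in U$ for all $g\in A$.

We use the following terms.

- $X$ is the set of conjugates of elements of $S$.
- A *frame* is a conjugate ${}^gS$, with its Coxeter graph.
- An *edge* is an ordered pair $(s,t)$ of adjacent elements of a frame.
- The *points* of the *edge group* $\langle s,t\rangle$ are the conjugates of $s$ and $t$ within that group.
- A *flag* is an ordering $s_1,\dots,s_n$ of a frame whose initial segments $I_k$ are connected.

For a flag of $S$, put $z_k=\delta_{I_k}^{h_{I_k}}$. This is the full twist of $A_{I_k}$, and it is central there. Define $z_k$ for other flags by conjugation. By (3), the $z_k$ generate a free abelian group of rank $n$.

For $k<n$, Corollary 2 gives:
$$\psi\text{ is injective on the group of }u\in U\text{ commuting with all }z_j,\ j\ne k.\tag{5}$$

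**Lemma 3.** *Apply Proposition 1 to $T=\phi\langle z_1^N,\dots,z_n^N\rangle$. The eigenvectors can be numbered so that, for each $k<n$, the map $\psi(z_k^N)$ has exactly two eigenspaces, spanned by $u_1,\dots,u_k$ and by $u_{k+1},\dots,u_n$.*

*Proof.* Let $C_k$ be the centralizer of $A_{I_{k-1}}$ in $A_{I_{k+1}}$, where $I_0=\emptyset$. It commutes with $z_j$ for $j\ne k$, and with $C_l$ for $|k-l|\ge2$.

We first show that $C_k$ contains a nonabelian free group. For this we may assume the frame is $S$. Let $y$ be the full twist of the component of $s_{k+1}$ in $I_{k-1}\cup\{s_{k+1}\}$. Both $z_k$ and $y$ lie in $C_k$.

By (3), they act on the plane $V_{I_{k+1}}\cap V_{I_{k-1}}^\perp$ as unitary pseudo-reflections whose eigenvalues are positive powers of $q$. Their lines are the projections of $\alpha_{s_k}$ and $\alpha_{s_{k+1}}$, which are distinct. These lines are non-orthogonal even at $q=1$, because the inverse Gram matrix of a connected simple system has positive entries. So the four eigenlines are distinct. By ping-pong over $\hat K$,
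$$\text{large powers of }z_k\text{ and }y\text{ generate a free group of rank }2.\tag{6}$$

Choose a nonabelian free group $F_k\le C_k\cap U$. By (5), $\psi(F_k)$ is nonabelian and free. It centralizes $\rho'(T_k)$, where $T_k=\phi\langle z_j^N:j\ne k\rangle$. Hence two of the $n$ eigencharacters agree on $T_k$, say those indexed by the pair $\epsilon_k=\{i,j\}$.

The set $\tau(T_k\cap T^\circ)$ spans a hyperplane, which must be $\{v_i=v_j\}$. So $\epsilon_k$ is unique. These $n-1$ hyperplanes meet in a line. Therefore the $\epsilon_k$ are the edges of a tree on $\{1,\dots,n\}$.

Let $\Pi_k$ be the plane spanned by the two eigenvectors indexed by $\epsilon_k$. The group $F_k$ preserves $\Pi_k$ and each other eigenline. Its commutator subgroup acts trivially on those lines. It acts irreducibly on $\Pi_k$, since its image is not solvable.

If $|k-l|\ge2$, then $F_l$ commutes with $F_k$ and so preserves $\Pi_k$. Thus $\Pi_k\cap\Pi_l$ cannot be a line, and $\epsilon_k\cap\epsilon_l=\emptyset$. The tree is therefore a path, and we can number its vertices so that $\epsilon_k=\{k,k+1\}$.

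Finally, $\phi(z_k^N)$ lies in $T_l$ for every $l\ne k$, and has no nontrivial power in $T_k$. This gives the stated eigenspaces. ∎

Every $s\in X$ begins a flag. Running the last step of the proof with $s^N$ in place of $z_1^N=s^{2N}$ requires only replacing that generator of $T$; the rest of the proof is unchanged. So $\psi(s^N)$ is diagonalizable, with eigenvalues of multiplicities $1$ and $n-1\ge2$.

These eigenvalues lie in $K$, because their multiplicities differ. They are therefore units of $\Lambda$. They equal $1$ at $q=1$, so they are powers of $q$. Hence

> $\psi(s^N)$ is a power of $q$ times a unitary pseudo-reflection, with a line $\ell_s\subset V'_K$ and eigenvalue $q^{a_s}$, where $a_s\ne0$.

For $u\in U$ we have $\psi(u)\ell_s=\ell_{{}^us}$.

**Lemma 4.**

1. *The lines of the points of an edge group lie in a plane. They are pairwise distinct and non-orthogonal.*
2. *Distinct commuting elements of a frame have orthogonal lines.*
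3. *The lines of a three-vertex path in a frame are not coplanar.*

*Proof.* Two nontrivial unitary pseudo-reflections commute exactly when their lines are equal or orthogonal.

(1) Take a flag beginning with the edge. Swapping its first two entries, or conjugating it by the edge group, leaves $z_2,\dots,z_n$ unchanged. So it leaves $\Pi_1$ unchanged, and all the lines lie in $\Pi_1$.

Modulo its center, a dihedral Artin group is a Fuchsian triangle group. Its two generators are primitive parabolics with the same orientation. Distinct points have distinct images there, since they have equal length, and so they fix distinct cusps. Their $N$-th powers therefore do not commute. Now apply (5) with $k=1$.

(2) Let $s,t$ be the two elements. Their lines are equal or orthogonal. Choose a flag that starts along the path from $s=s_1$ to $t=s_k$. Then $s$, $t$ and $\delta^h$ commute with all $z_j$ for $j\ne k-1$.

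If $\ell_s=\ell_t$, the commuting matrices $\psi(s^N)$, $\psi(t^N)$, $\psi(\delta^h)$ are multiplicatively dependent. By (5), so are $s^N$, $t^N$, $\delta^h$. But the images of these three elements under $\rho$ are independent.

(3) Start a flag with the path. If $\ell_{s_3}\subset\Pi_1$, then $\psi(s_3^N)$ commutes with $\psi(z_2^N)$. This contradicts (5) and (6) for $k=2$. ∎

## 5. Extracting roots

Call $t$ a *neighbor* of $s$ if they are distinct points of an edge group. For $\theta\in K^\times$, let $D_{s,\theta}$ multiply $\ell_s$ by $\theta$ and fix $\ell_s^\perp$ pointwise. By Lemma 4(1), for each neighbor $t$ there is a unique $\theta=\theta(s,t)$ with
$$D_{s,\theta}\,\ell_t=\ell_{{}^st}.$$
Explicitly, fix $0\ne v\in\ell_s$ and write $\ell_t=K(v+y_t)$ with $0\ne y_t\in\ell_s^\perp$. Then $y_t=\theta(s,t)\,y_{{}^st}$. We need two rules.

**(O)** *If two neighbors $t,t'$ of $s$ are distinct commuting elements of a frame, then $\theta(s,t)\overline{\theta(s,t')}=1$.*

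Indeed, $\langle y_t,y_{t'}\rangle=-\langle v,v\rangle=\langle y_{{}^st},y_{{}^st'}\rangle$.

**(C)** *Let $P$ be an edge group whose plane does not contain $\ell_s$. Suppose $D_{s,\theta}\ell_t=\ell_{{}^st}$ for two points $t$ of $P$. Then $\theta(s,t)=\theta$ for every point $t$ of $P$ that is a neighbor of $s$.*

Indeed, $D_{s,\theta}$ carries the plane of $P$ to that of ${}^sP$. It preserves $\ell_s+\ell_t$, which meets these two planes in $\ell_t$ and $\ell_{{}^st}$. Note that a point lying in a frame with $s$ and commuting with it satisfies the hypothesis for every $\theta$.

The next lemma is where we use that $A$ is not of type $A_n$ or $B_n$.

**Lemma 5.** *For every edge $(s,t)$, the scalar $\theta=\theta(s,t)$ satisfies $\theta\bar\theta=1$.*

*Proof.* Call an edge of $S$ unitary if the conclusion holds for all its conjugates. By (O), if $(s,t)$ is unitary, so is every edge $(s,t')$ of $S$. If the label is odd, then $(t,s)$ is conjugate to $(s,t)$. So it suffices to find one unitary edge in types $D,E,H$, and to treat both orientations of the middle edge in type $F_4$. The calculations below take place in an arbitrary frame.

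*Types $D$ and $E$.* At the branch vertex, the three values satisfy $\theta_i\bar\theta_j=1$ for $i\ne j$. So they are equal, and $\theta_i\bar\theta_i=1$.

For the other types, take a path $a,b,d$ with $m(a,b)\in\{4,5\}$ and $m(b,d)=3$. Put $g=adb$ and $x_k=g^{-k}xg^k$. Indices are taken modulo $3$ for label $4$, and modulo $5$ for label $5$, since that power of $g$ is central in $\langle a,b,d\rangle$. The relations $ad=da$ and $bdb=dbd$ give
$$a_1=b^{-1}ab,\qquad d_1=b^{-1}db,\qquad d_2=a_1^{-1}ba_1,\qquad d_{-1}=aba^{-1}.$$
So the edge groups $P_k=\langle a_k,b_k\rangle$ and $P_k^*=\langle b_k,d_k\rangle$ have among their points
$$P_k:\ d_{k-1},a_k,b_k,a_{k+1},d_{k+2};\qquad P_k^*:\ d_k,b_k,d_{k+1}.$$
The entries of each list are distinct, except that $d_{k-1}=d_{k+2}$ for label $4$. Also, $a_k$ and $d_k$ are commuting elements of a frame.

*Label $4$.* Take $s=a_1$. Using $P_0$ and $P_1$, write
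$$y_{a_0}=\xi y_{b_0},\qquad y_{d_2}=\eta y_{a_0},\qquad y_{a_2}=\xi'y_{d_0}.$$
Modulo $\ell_{d_1}\subset\ell_s^\perp$, the planes of $P_0^*$ and $P_2$ give $y_{d_0}\equiv y_{b_0}$ and $y_{a_2}\equiv y_{a_0}$. Lemma 4(3), for the path $a_1,b_0,d_1$, gives $y_{b_0}\not\equiv0$. Hence $\xi'=\xi$.

Orthogonality gives $\langle y_{a_0},y_{d_0}\rangle=-\langle v,v\rangle=\langle y_{d_2},y_{a_2}\rangle$, so $\eta\bar\xi=1$. Since ${}^{a_1}d_2=b_0$, we get $\theta(a_1,d_2)=\eta\xi=\xi/\bar\xi$. The edge $(a_1,d_2)$ is conjugate to $(a,b)$. This applies to both orientations in $F_4$.

*Label $5$.* Take $s=d_1$ and abbreviate $\theta(t)=\theta(s,t)$. The groups $P_0^*,P_1^*,P_2,P_4$ show that $b_0,d_0,d_2,a_3,a_0,d_3$ are neighbors of $s$.

By Lemma 4(3), the planes of $P_0$ and $P_1$ do not contain $\ell_s$. Neither does the plane of $P_3$. Otherwise it would equal the plane of $P_0^*$, so it would contain $\ell_{b_0}$ and $\ell_{d_2}$, and so it would equal the plane of $P_0$.

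Both $P_0$ and $P_1$ contain $a_1$, which commutes with $s$. So (C) gives
$$\theta(a_0)=\theta(b_0)=\theta(d_2)=:\xi,\qquad\theta(d_0)=\theta(d_3)=:\eta.$$
Rule (O), applied to $a_0,d_0$ and to $a_3,d_3$, gives $\xi\bar\eta=1$ and $\theta(a_3)=\xi$. Now $P_3$ contains $d_2$, $a_3$ and $d_0$, so (C) gives $\eta=\xi$. Thus $\xi\bar\xi=1$, where $\xi$ is the value on the edge $(d_1,b_0)$. ∎

Choose a primitive vector $v_s\in V'_\Lambda$ spanning $\ell_s$, and put
$$\nu_s=\langle v_s,v_s\rangle,\qquad\omega(s,t)=\frac{\langle v_s,v_t\rangle\langle v_t,v_s\rangle}{\nu_s\nu_t}.$$
The function $\omega$ depends only on the two lines. Note that $\nu_s(1)>0$.

**Lemma 6.** *The number $\lambda_s=a_s/N$ is a nonzero integer depending only on the conjugacy class of $s$. With $Q_s=q^{\lambda_s}$, every edge has $\theta(s,t)=-Q_s$.*

*Proof.* First let $(s,t)$ have label $3$. Put $u={}^st$ and $\theta=\theta(s,t)$. Conjugation by $st$ permutes $s,t,u$ cyclically. Choose vectors $w_s,w_t,w_u$ spanning the three lines, with sum zero.

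The unitary map $D_{s,\theta}$ sends $w_t$ to $w_t+w_s=-w_u$. By cyclic symmetry, the three vectors have the same norm $\nu$. Moreover
$$\langle w_t,w_s\rangle=\frac{\nu}{\theta-1},\qquad\langle w_u,w_t\rangle=-\nu-\frac{\nu}{\theta^{-1}-1}=\frac{\nu}{\theta-1}.$$
Hence $\theta(t,u)=\theta$ and $\omega(s,t)=-\theta/(1-\theta)^2$.

Since $\omega(s,u)=\omega(s,t)$, we have $\theta(s,u)=\theta^{\pm1}$. The value $\theta^{-1}$ would give the distinct points $t$ and ${}^{s^2}t$ the same line. So $\theta(s,u)=\theta$.

Iterating gives $D_{s,\theta}^N\ell_t=\psi(s^N)\ell_t$, so $\theta^N=q^{a_s}$. As $\theta\in K$, the number $\lambda_s$ is an integer and $\theta=\pm Q_s$. The sign is negative because $\omega$ has no pole at $q=1$. The equality $\theta(t,u)=\theta$ gives $\lambda_t=\lambda_s$.

Each conjugacy class in $X$ is connected by edges of label $3$. Indeed, the class contains such an edge of $S$. Every element of $S$ commutes with an endpoint of that edge, so it preserves the component of the edge. Thus $\lambda$ is a class function.

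Finally, an edge $(s,t)$ of label $4$ or $5$ lies in a frame with an edge $(s,t')$ of label $3$. For label $5$ this uses that the two orientations are conjugate. By (O) and Lemma 5, $\theta(s,t)=\theta(s,t')$. ∎

Define the unitary pseudo-reflections $R_s=D_{s,-Q_s}$. For $s,t$ in a common frame, $R_s^{\pm1}$ sends $\ell_t$ to the line of $s^{\pm1}ts^{\mp1}$.

Let $w$ be a word in $S^{\pm1}$ representing $g\in A$, and let $R_w$ be the corresponding product of matrices. Induction on the length of $w$ gives
$$R_w\ell_t=\ell_{{}^gt},\qquad R_wR_tR_w^{-1}=R_{{}^gt}\tag{7}$$
for all $t\in S$. It follows for all $t\in X$.

On the plane of an edge $(s,t)$, the map $R_sR_t$ is not scalar. It has determinant $Q_sQ_t$ and trace $(1+Q_s)(1+Q_t)\omega(s,t)-Q_s-Q_t$. By (7), its square is scalar for label $4$, and its fifth power is scalar for label $5$. Together with the proof of Lemma 6, this gives
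$$\omega(s,t)=\begin{cases}Q_s/(1+Q_s)^2&\text{for label }3,\\(Q_s+Q_t)/\big((1+Q_s)(1+Q_t)\big)&\text{for label }4,\\\kappa Q_s/(1+Q_s)^2&\text{for label }5.\end{cases}\tag{8}$$
Here $\kappa=2\pm2\cos(k\pi/5)$ with $k\in\{1,2\}$, so $\kappa$ is positive and irrational.

For $J\subset S$, let $\Omega_J$ be the symmetric matrix with diagonal entries $1$, entries $-\sqrt{\omega(s,t)}$ on edges, and other entries $0$. The Coxeter graph is a tree. So the Gram matrix of $(v_s)_{s\in J}$ is obtained from $\Omega_J$ by scaling rows and columns, and its determinant is $\det\Omega_J\prod_{s\in J}\nu_s$.

If $\lambda$ is constant, then $\det\Omega_S\to1$ as $Q_s\to0$. In type $F_4$, let $\lambda,\mu$ be the two exponents and $\sigma=\lambda+\mu$. Expanding gives
$$\det\Omega_S=\frac{1-q^\sigma+q^{2\sigma}}{(1+q^\lambda)^2(1+q^\mu)^2}.\tag{9}$$
In every case, then, $(v_s)_{s\in S}$ is a basis of $V'_K$. This has two consequences.

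First, a linear map fixing every $\ell_t$ is scalar, by Lemma 4(1) and connectedness of the graph. Using (7) and comparing determinants,
$$R_w\in\pm q^{\mathbb Z}\,\psi(u)\quad\text{if }w\text{ represents }u\in U.\tag{10}$$

Second, by (8) we can rescale the basis along the tree so that all $R_s$, $s\in S$, have matrices in $\mathrm{GL}_n(\Lambda)$. By (7), the same then holds for all $s\in X$. Therefore
$$(1+Q_s)(1+Q_t)\,\omega(s,t)=\operatorname{tr}\big((R_s-1)(R_t-1)\big)\in\Lambda\qquad(s,t\in X).\tag{11}$$

## 6. Identifying the representation

We now study the zeros of the norms $\nu_s$.

**Lemma 7.** *Every zero $q=\zeta\in\mathbb C^\times$ of $\nu_s$ is simple and lies on the unit circle. The set of zeros depends only on the conjugacy class of $s$.*

*Proof.* Since $\psi(s^N)$ preserves $V'_\Lambda$ and $v_s$ is primitive,
$$(q^{a_s}-1)\langle x,v_s\rangle/\nu_s\in\Lambda\qquad(x\in V'_\Lambda).$$
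If the functional $\langle\cdot,v_s\rangle$ is nonzero at $\zeta$, then $\zeta^{a_s}=1$ and the zero is simple.

Otherwise the form degenerates at $\zeta$. Then $|\zeta|=1$, and $v_s(\zeta)$ is a nonzero vector of the radical. By (2), the derivative of $\nu_s$ with respect to $\vartheta$ is nonzero there.

By (7), the norms for conjugate elements differ by a factor $F\bar F$ with $F\in K^\times$. Such a factor has even order at every point of the unit circle. ∎

**Lemma 8.** *Let $H$ be a finite-dimensional nondegenerate complex Hermitian space. Let $G$ be generated by unitary pseudo-reflections with eigenvalues different from $\pm1$. Suppose that their lines span $H$ and have connected non-orthogonality graph. Then no finite-index subgroup of $G$ preserves a nonzero totally isotropic subspace.*

*Proof.* A subspace invariant under a generator contains its line or is orthogonal to it. So $G$ is irreducible. Suppose a finite-index subgroup $G_0$, which we may take normal, preserves a nonzero totally isotropic subspace $I$. Take $I$ minimal.

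If $\dim I\ge2$, then $RI\cap I\ne0$ for each generator $R$. So $RI=I$, contradicting irreducibility.

Thus $G_0$ has an isotropic eigenvector $e$, with character $\eta$ say. Let $R$ be a generator or its inverse, with line $\mathbb Cv$ and eigenvalue $\theta$. Then
$$\langle R^ke,e\rangle=(\theta^k-1)|\langle e,v\rangle|^2/\langle v,v\rangle.$$
So either $Re=e$, or $e,Re,R^2e$ are pairwise non-orthogonal eigenvectors of $G_0$. In the second case, which occurs for some $R$, their characters satisfy $\eta_i\bar\eta_j=1$ for $i\ne j$. They are then equal and unitary.

Hence $G$ permutes the isotropic $\eta$-eigenvectors, and so these span $H$. Thus $G_0$ acts by scalars of modulus one, and $G$ is relatively compact. By Schur's lemma the form is definite, a contradiction. ∎

**Lemma 9.** *Let $\zeta=e^{i\vartheta}$ with $0<\vartheta<\pi$, and suppose $J=\{s\in S:\nu_s(\zeta)=0\}$ is nonempty. Assume that $Q_s(\zeta)\ne\pm1$ for $s\in J$, and that $\omega(\zeta)\ne0$ on the edges within $J$. Then*
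$$\operatorname{rank}\Omega_J(\zeta)\le n-\#\{j:\beta'_j>\vartheta\}.$$

*Proof.* Work over $\mathbb C[[\varepsilon]]$, with $p=e^{i(\vartheta+\varepsilon)/2}$ and the involution that conjugates coefficients. Let $C$ be the set of conjugates of elements of $J$. Let $Y'=V'_{\mathbb C[[\varepsilon]]}$, and let $Y\subset Y'$ be spanned by the $v_s$ with $s\in C$.

For $s,t\in C$, the function $\omega(s,t)$ is regular at $\zeta$ by (11). Both $\nu_s$ and $\nu_t$ vanish there, so $\langle v_s,v_t\rangle$ does too. Thus $\varepsilon^{-1}\langle\ ,\ \rangle$ induces a Hermitian form on $Y/\varepsilon Y$. Let $H$ be the quotient by its radical.

By Lemma 7, each $v_s$ with $s\in C$ is non-isotropic in $H$. So $\dim H\ge\operatorname{rank}\Omega_J(\zeta)$.

The group generated by the $R_s$, $s\in C$, preserves $Y$ and acts on $H$ as in Lemma 8. For the connectedness hypothesis, edges of label $3$ connect each conjugacy class, and the middle edge of $F_4$ joins the two classes if both occur.

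By (10), a finite-index subgroup of this group preserves $Y'$. That subgroup preserves the image of $Y\cap\varepsilon Y'$ in $H$, which is totally isotropic. By Lemma 8 this image is zero.

So $H$ is a quotient of the image of $Y$ in $Y'/\varepsilon Y'$. That image is totally isotropic for the form (2) of $A'$. It therefore meets a positive definite subspace of dimension $\#\{j:\beta'_j>\vartheta\}$ trivially. ∎

**Lemma 10.** *After precomposing $\bar\phi$ with a standard automorphism, $\lambda_s=1$ for all $s$.*

*Proof.* Precomposing with $\iota$ changes the signs of all the exponents.

Suppose first that $\lambda$ is constant, and arrange $\lambda>0$. For all but finitely many $\zeta$ on the unit circle, the form on $V'$ is definite (of either sign) exactly when all edge values $\omega(\zeta)$ are positive and $\Omega_S(\zeta)$ is positive definite. This condition depends only on $\zeta^\lambda$. By (2), it describes the proper arc $|\arg\zeta|<2\pi/h'$. Such an arc has no nontrivial rotational symmetry, so $\lambda=1$.

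Now let $A$ have type $F_4$, with generators $s_1,\dots,s_4$ in order and exponents $\lambda,\lambda,\mu,\mu$. Using $\iota$ and the graph symmetry, assume $\lambda\ge|\mu|$. Then $\sigma=\lambda+\mu\ge0$.

Consider the points of the unit circle where the Gram determinant has odd order. They do not depend on the basis. By Lemma 7 and (9), they are the $2\sigma$ zeros of $1-q^\sigma+q^{2\sigma}$. By (2), they are the eigenvalues of $c'$ of odd multiplicity. Hence
$$\sigma\in\{1,2\},\qquad h'=6\sigma.$$

For $0\le\vartheta<\pi/(3\sigma)$ the form is definite. So Cauchy–Schwarz gives
$$\omega(s_1,s_2)=\frac1{4\cos^2(\lambda\vartheta/2)}\le1$$
on this interval, and therefore $\lambda\le2\sigma$. Apart from $(1,1)$, the only possibilities for $(\lambda,\mu)$ are $(2,-1)$, $(4,-2)$ and $(3,-1)$.

In the first two cases $\lambda+2\mu=0$. Let $z=(s_2s_3s_4)^6$, the full twist of $\langle s_2,s_3,s_4\rangle$. By (7), the matrix $(R_{s_2}R_{s_3}R_{s_4})^6$ is scalar on $\ell_{s_2}+\ell_{s_3}+\ell_{s_4}$. It is trivial on the quotient by this subspace, and has determinant $1$. So all its eigenvalues are roots of unity. By (10), the eigenvalues of $\psi(z^N)$ all have the same valuation. By Proposition 1, applied to the flag $s_2,s_3,s_4,s_1$, a nontrivial power of $z$ is then a power of $\delta^h$. This is false.

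In the last case take $\zeta=e^{i\pi/4}$. By (8), $\omega(s_2,s_3)$ has a simple zero at $\zeta$, whereas $\omega(s_2,s_3)\nu_{s_2}\nu_{s_3}$ has even order. So the set $J$ of Lemma 9 is $\{s_1,s_2\}$ or $\{s_3,s_4\}$. Each $Q_s(\zeta)$ is a primitive eighth root of unity. So $\omega(\zeta)=1/(2\pm\sqrt2)$ on the edge of $J$, and $\Omega_J(\zeta)$ has rank $2$. But $h'=12$, so $A'$ has exponents $1,5,7,11$. Lemma 9 then bounds the rank by $1$, a contradiction. ∎

We assume from now on that $\lambda=1$.

**Proposition 11.** *The groups $A$ and $A'$ have the same type. After identifying them, there is a unitary $M\in\mathrm{GL}(V_\Lambda)$ with $\rho\phi(u)=M\rho(u)M^{-1}$ for all $u\in U$.*

*Proof.* Put $x=p+p^{-1}$. By (8), each edge $e$ of $S$ has $\omega=\kappa_e/x^2$, where $\kappa_e$ is $1$, $2$ or $\kappa$ according to its label. So $x\Omega_S=x-E$, where $E$ is the adjacency matrix of the graph with weights $\sqrt{\kappa_e}$.

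Suppose some $\nu_s$ vanishes at $e^{i\vartheta}$ with $0<\vartheta<\pi$. All edge values of $\omega$ are finite and nonzero there. By parity of orders along the edges, $J=S$ in Lemma 9. So $x-E$ has rank at most $n/2$ at $x=2\cos(\vartheta/2)>0$.

However, the spectrum of $E$ is symmetric about $0$, and its largest eigenvalue is simple. So a positive eigenvalue has multiplicity at most $\max(1,(n-2)/2)<n/2$. This is a contradiction.

Since $\nu_s$ has real coefficients, its only possible zero is a simple one at $q=-1$. Also $\nu_s$ lies in $p\Lambda$, is bar-invariant, and is positive at $1$. After scaling $v_s$ by a real constant, we get $\nu_s=x$.

Compare the basis $(v_s)_{s\in S}$ with the simple roots of $V'$. If $d\in\Lambda$ is the determinant of the change of basis, then
$$\det(x-E)=d\bar d\,\det(x-E'),$$
where $E'$ is the adjacency matrix of $A'$ with weights $2\cos(\pi/m'_e)$. Both determinants are monic of degree $n$ in $x$. So $d\bar d=1$, and the two polynomials agree.

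Their coefficients of $x^{n-2}$ give $\sum\kappa_e=\sum4\cos^2(\pi/m'_e)$. Each graph has at most one label above $3$. So the largest labels agree, and $\kappa=4\cos^2(\pi/5)$ in type $H$. The largest roots then give $2\cos(\pi/h)=2\cos(\pi/h')$. Rank, largest label and Coxeter number determine the type.

Identify $A$ with $A'$ by a graph isomorphism, using the same bipartition in both. On an edge of $S$, the element $\langle v_s,v_t\rangle\in p\Lambda$ has norm $\kappa_e$. So it equals $\langle\alpha_s,\alpha_t\rangle$ up to a factor $\pm q^k$. Rescaling the $v_s$ by such factors along the tree makes the two Gram matrices equal.

Then $M:\alpha_s\mapsto v_s$ is unitary and invertible over $\Lambda$, and $R_s=M\rho(s)M^{-1}$. By (10), the asserted identity holds up to a factor $\pm q^k$. Since $\phi$ preserves length, determinants give $k=0$. Both sides are the identity at $q=1$, so the sign is positive. ∎

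## 7. Proof of Theorem A

### Step 1: removing $M$

Fix a flag of $S$, and take $f$ and $u_1,\dots,u_n$ as in Lemma 3. By (3), the projections $(\rho(z_k)-1)/(q^{h_{I_k}}-1)$ preserve $L(1)$. So $L(1)$ splits along the common eigenlines of the $\rho(z_k)$, and $ML(1)$ splits along the $u_i$.

By Proposition 1(3), $ML(1)=L(f(v))$ for some $v$. Translate coordinates so that $v=0$. Put $g=f(0)$ and $M_0=\rho(g)^{-1}M$.

Both $M_0$ and its inverse have entries in $\Lambda\cap\mathcal O=\mathbb R[q]$. In an orthonormal basis of $V$, unitarity reads
$$\overline{M_0}^{\,\mathsf T}=\Theta M_0^{-1}\Theta^{-1},\qquad\Theta=(1-qc)B.$$
The right side is regular at $q=0$. So $M_0$ is also regular at $q=\infty$, and hence is constant. It preserves $\chi$, so it is orthogonal and commutes with $c$.

By Proposition 1(4), $M_0\alpha_{s_1}$ is a root. Evaluating at $q=1$ shows that $M(1)\in WM_0$, so $M(1)\alpha_{s_1}$ is a root. But $M(1)$ does not depend on the flag, and every $s\in S$ begins a flag. Thus $M(1)$ and $M_0$ send all simple roots to roots. It follows that $M_0$ normalizes $W$ and permutes the roots.

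Therefore $r_\alpha\mapsto r_{M_0\alpha}$ defines an automorphism $\Psi$ of the dual monoid. It fixes $\delta$ and satisfies $\rho\Psi=M_0\rho M_0^{-1}$.

We check that $\Psi$ is standard. Write $M_0=w\gamma$, with $w\in W$ and $\gamma$ a graph symmetry. Put $y=1$ if $\gamma$ preserves $S_\pm$, and $y=\delta_+$ if it exchanges them. The automorphism $x\mapsto{}^y\gamma(x)$ fixes $\delta$, and it sends $S$ to atoms by the dual relations.

If $y_W$ denotes the image of $y$ in $W$, then $wy_W^{-1}$ centralizes $c$. The centralizer of a Coxeter element is the cyclic group it generates, so $wy_W^{-1}=c^j$ for some $j$. For $s\in S$, the atoms $\Psi(s)$ and ${}^{\delta^jy}\gamma(s)$ lie over the same reflection, so they are equal. Thus $\Psi$ is standard.

Replace $\phi$ by $u\mapsto\Psi^{-1}(g^{-1}\phi(u)g)$, and change $\bar\phi$ accordingly. We now have
$$\rho\phi=\rho\ \text{ on }U,\qquad f(0)=1.$$

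### Step 2: one flag

Call a flag *good* if $\phi$ fixes a nontrivial power of each of its elements $z_k$. We show that our chosen flag is good.

Let $I=I_k$ and $\mathbf 1_k=e_1+\dots+e_k$. By Lemma 3, the vectors $u_1,\dots,u_k$ span $V_I$ over $\hat K$, and the others span $V_I^\perp$. By (3) and Proposition 1(3),
$$L(f(j\mathbf 1_k))=L(\delta_I^j)\qquad(j\ge0).$$

Suppose $f(j\mathbf 1_k)=\delta_I^j$. Then $f((j+1)\mathbf 1_k)=\delta_I^jw$, where $w$ is simple and $L(w)=L(\delta_I)$. By (4), $w=\delta_I$. By induction, $f(j\mathbf 1_k)=\delta_I^j$ for all $j\ge0$.

Choose $a>0$ with $z_k^a\in U$ and $\phi(z_k^a)\in T^\circ$. The eigenvalue valuations of this element are $ah_I\mathbf 1_k$. So $\phi(z_k^a)=f(ah_I\mathbf 1_k)=z_k^a$.

### Step 3: all flags

Take a good flag and $k<n$. Suppose $u\in U$ commutes with all $z_j$ for $j\ne k$. Then $u$ and $\phi(u)$ both centralize nontrivial powers of these $z_j$, and they have the same Burau matrix. By Corollary 2,
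$$\phi(u)=u.\tag{12}$$
So a flag is good if it differs from a good flag in only one $z_k$.

Two flags of a frame with the same first element are linear extensions of the same rooted tree. They are therefore connected through flags by swaps of consecutive entries. Swapping the first two entries moves the root along an edge. Each swap changes only one $z_k$. Hence, if one flag of a frame is good, all are.

Conjugating a flag by $s_1^{\pm1}$ changes none of its $z_k$, and any element of a frame can be taken as $s_1$. So goodness passes from the frame ${}^gS$ to ${}^{gs^{\pm1}}S$ for each $s\in S$. All flags are therefore good. By (12),
$$\phi(s^N)=s^N\qquad\text{for all }s\in X.$$

### Step 4: from powers to the whole subgroup

Let $\bar u\in\bar U$, and let $u,u'\in A$ be lifts of $\bar u$ and $\bar\phi(\bar u)$. For $s\in S$, apply Step 3 to $s$ and to ${}^us$. This gives
$$u's^Nu'^{-1}\equiv us^Nu^{-1}\pmod{Z(A)}.$$
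Both sides have length $N$, so they are equal. Thus $u^{-1}u'$ commutes with $s^N$ for every $s\in S$. By (DMM) it is central, and $\bar\phi(\bar u)=\bar u$.

We have modified the original embedding only by standard isomorphisms. This proves Theorem A. ∎

## 8. Proofs of the corollaries

**Corollary B.** By [CuP], commensurable irreducible spherical Artin groups have the same rank and commensurable central quotients. By Theorem A, none of the types listed there is commensurable with another type. The remaining types are $A_n$, $B_n$ and $I_2(m)$, which are treated in [CuP]. ∎

**Corollary C.** Theorem A shows that $\operatorname{Aut}(\bar A)\to\operatorname{Comm}(\bar A)$ is surjective, and that every automorphism of $\bar A$ is standard. The argument of Step 4 shows that this map is injective. An injective endomorphism of a finite-index subgroup extends to an automorphism of $\bar A$. Its image has the same index, so the endomorphism is surjective.

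Let $z$ generate $Z(A)$. The kernel of the surjection $\operatorname{Aut}(A)\to\operatorname{Aut}(\bar A)$ consists of the transvections
$$x\mapsto xz^{\eta(x)},\qquad\eta\in\operatorname{Hom}(A,\mathbb Z),\quad1+\eta(z)=\pm1$$
(compare [CC]).

Outside type $F_4$, the map $\eta$ is a multiple of the length, and the positive generator $z$ has length greater than $2$. So the kernel is trivial, and $\operatorname{Out}(A)=\operatorname{Out}(\bar A)$. This group is generated by the graph symmetries and $\iota$, which commutes with them and reverses length. By [BS], the only nontrivial inner graph symmetry is conjugation by the classical Garside element. Among our types it occurs exactly for $E_6$ and for $D_n$ with $n$ odd. This gives every row of the table except $F_4$.

In type $F_4$, the abelianization is $\mathbb Z^2$, and $z$ maps to $(12,12)$. So the kernel is infinite cyclic, generated by
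$$s_1\mapsto s_1z,\qquad s_2\mapsto s_2z,\qquad s_3\mapsto s_3z^{-1},\qquad s_4\mapsto s_4z^{-1}.$$
The graph symmetry inverts this transvection, and $\iota$ commutes with both. These three automorphisms generate $D_\infty\times\mathbb Z/2$. That group acts faithfully on the abelianization, so it meets the inner automorphisms trivially. Hence it is $\operatorname{Out}(A)$, and $\operatorname{Out}(\bar A)=(\mathbb Z/2)^2$. ∎
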